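\documentclass[aps,preprint]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\bS}{\mathbf S}
\newcommand{\bL}{\mathbf L}
\newcommand{\bI}{\mathbf I}
\newcommand{\bD}{\mathbf D}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bM}{\mathbf M}
\newcommand{\bU}{\mathbf U}
\newcommand{\bR}{\mathbf R}
\newcommand{\bq}{\mathbf q}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Do the Transition Lines of the Triangular XXZ Antiferromagnet\\
Reach the Heisenberg Point at Finite Temperature?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classical XXZ antiferromagnet on the triangular lattice is studied near its
Heisenberg point by rigorous methods. At every temperature $T>0$ there is an
interval of anisotropies around the isotropic value in which the spin and vector
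chirality correlations decay exponentially, for all boundary conditions. In this
interval the spin stiffness and the vorticity modulus both vanish, and an imposed
vortex costs a bounded free energy. The Kosterlitz-Thouless and chiral transition
temperatures therefore tend to zero as the Heisenberg point is approached from
either side. The proof uses no correlation inequalities and allows couplings of
either sign. It does not exclude a singularity confined to rotation invariant
quantities.
\end{abstract}
\maketitle

\section{Introduction}

The $120^\circ$ ground states of the classical Heisenberg antiferromagnet on the
triangular lattice form a copy of SO(3), so the model supports $Z_2$ vortices.
Kawamura and Miyashita~\cite{KM} proposed that these unbind at a finite
temperature, as in the Kosterlitz-Thouless (KT) theory~\cite{KT}. Southern and
Xu~\cite{SX} computed the vorticity modulus~\cite{KK} and found it to be nonzero
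below $T\approx0.31J$. Stephan and Southern~\cite{SS} then combined their
easy-axis simulations~\cite{SS2} with the easy-plane data of Capriotti et
al.~\cite{Cap}. They argued that up to four transition lines meet at this
temperature at the isotropic point. Kawamura, Yamamoto and Okubo~\cite{KYO} gave
further support to a vortex transition with a finite spin correlation length. On
the other hand, Wintel et al.~\cite{WEA} interpreted their data as a crossover,
and Misawa and Motome~\cite{MM} found that the transition lines fall steeply at
very small anisotropy. All of this evidence is numerical or heuristic.

Rigorous results have recently been obtained for related models. Exponential decay
at all temperatures in the square lattice Heisenberg ferromagnet was proved by
OpenAI~\cite{OAI}, by Ding, Huang and Yang~\cite{DHY} and by Li~\cite{Li}.
Pei~\cite{Pei} showed that it survives a small anisotropy. These theorems require
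ferromagnetic couplings. Pei also treats couplings of either sign for spins with
four or more components, using estimates from an OpenAI manuscript on the O(4)
model, but notes that the argument does not reach three components. For the
$\mathrm{RP}^2$ and $\mathrm{RP}^3$ models, which have $Z_2$ vortices,
Oshikawa~\cite{Osh} reported the bound $C\exp(-c\ln^2r)$ on correlations. That
work leaves open exponential decay, the binding of vortices and the frustrated
magnet itself.

Here we prove exponential decay for the frustrated magnet, both at and near the
isotropic point, and deduce the behaviour of the stiffness, the vorticity and the
transition lines. None of the above theorems is used in the proof.

\section{The Model and Results}

The model of Ref.~\cite{SS} has unit spins $\bS_i\in\mathbb R^3$ and energy
\begin{equation}\label{model}
H=J\sum_{e=(i,j)}\bigl[S_i^xS_j^x+S_i^yS_j^y+A\,S_i^zS_j^z\bigr],\qquad J>0 .
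\end{equation}
The sum runs over the bonds of the triangular lattice, each of unit length and
with a fixed orientation. It costs nothing to replace $H/T$ by
\begin{equation}\label{general}
\cH_{\rm iso}+(A-1)\sum_eK_eS_i^zS_j^z,\qquad
\cH_{\rm iso}=\sum_eh_e,\quad
h_e=K_e\,\bS_i\cdot\bS_j+K_e'\,(\bS_i\cdot\bS_j)^2,
\end{equation}
with arbitrary $|K_e|,|K'_e|\le\beta$. Model (\ref{model}) is the case $K_e=J/T$,
$K'_e=0$.

Call a polynomial $F$ in finitely many spins \emph{odd} if it changes sign when
all spins are rotated by $\pi$ about one of the coordinate axes. Every component
of $\bS_i$ and of $\bS_i\times\bS_j$ is odd, and hence so is every component of
the vector chirality of a triangle. Let $B_r$ be the set of sites within distance
$r$ of a site $o$. Let $\av{\cdot}_{r,\tau}$ be the thermal average with the spins
outside $B_r$ fixed to a configuration $\tau$.

\begin{theorem}\label{thm1}
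For every $\beta>0$ there are $\delta>0$ and $\xi<\infty$ such that, if
$|A-1|\le\delta$ and $F$ is odd, then
\begin{equation}\label{decay}
|\av{F}_{r,\tau}|\le C_F\,e^{-r/\xi}\qquad\text{for all $r$ and all $\tau$.}
\end{equation}
The constant $C_F$ depends only on $\beta$ and on $F$, positioned relative to $o$.
\end{theorem}

Conditioning on the spins outside a disc shows that spin and chirality
correlations decay exponentially on tori, with free boundaries, and in every
infinite volume Gibbs state. The square lattice $\mathrm{RP}^2$ model is also of
the form (\ref{general}), with one bond direction switched off. Taking
$F=S_o^xS_o^y$ gives the exponential decay of its quadrupolar correlations, which
was left open in Ref.~\cite{Osh}.

The stiffness and the vorticity are responses to a twist. Given numbers $a_e$,
rotate $\bS_i$ about $z$ by the angle $ta_e$ in the energy of each bond $e=(i,j)$,
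and let $\cF(t)$ be the free energy. At $A=1$ the choice of axis is immaterial.
Consider an $N\times N$ rhombus with periodic boundaries. If $a_e$ is the
projection of the bond on a fixed direction, then $\rho_N=\cF''(0)/N^2$ is the
stiffness. If $a_e$ is the signed angle that the bond subtends at a core, placed
at the centre of a triangle in the middle of the sample, then $V_N=\cF''(0)$ is
the vorticity. Here the bonds that wrap around may be given any values of order
$1/N$. The vorticity modulus is the coefficient $v$ in
$V_N\simeq{\rm const}+v\ln N$~\cite{SX,SS2}.

\begin{theorem}\label{thm2}
For $|A-1|\le\delta$ there are $C,c>0$, independent of $N$, $r$ and $\tau$, such
that
\[
|\rho_N|\le CTe^{-cN},\qquad |V_N|\le CT .
\]
In particular $v=0$. Moreover, let $\tau'$ be obtained by rotating each $\tau_i$
about $z$ through the polar angle of $i$, measured from a core next to $o$. Then
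the free energies of $B_r$ with boundary conditions $\tau$ and $\tau'$ differ by
at most $CT$.
\end{theorem}

When $A=1$ and $\tau$ is a $120^\circ$ state, $\tau'$ is the boundary condition
that imposes a $Z_2$ vortex.

The proof has three stages. We first show that in the isotropic model a large disc
can be rotated at almost no cost. We then use this to construct local rotations
that nearly preserve the Gibbs measure. Finally these are made exact by an
iteration which also removes the anisotropy by a change of variables. Throughout,
$C$ and $c$ denote positive constants that depend at most on $\beta$.

\subsection{Rotating a disc}

In this subsection $A=1$ and $\cH=\cH_{\rm iso}$. A function is \emph{centred} if
its average over simultaneous rotations of all spins vanishes identically. Odd
functions are centred.

\begin{lemma}\label{lem1}
If $F$ is a bounded centred function of the spins in $B_r$ and $r\ge20$, then
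\[
|\av{F}_{4r,\tau}|\le C(\ln r)^{-1/2}\|F\|_\infty\qquad\text{for all $\tau$.}
\]
\end{lemma}

This is a counterpart of the annulus estimate of Ref.~\cite{OAI}, which also
exploits rotations about non-commuting axes. Our proof uses integration by parts,
as in Mermin's argument~\cite{Mer}, but carried to second order.

\begin{proof}
\emph{Identities.} The generators $\bL_i=\bS_i\times\nabla_i$ obey
$[L_i^a,L_i^b]=-\epsilon_{abc}L_i^c$. For $e=(i,j)$ define the spin current
$\bI_e=\bL_ih_e=-\bL_jh_e$ and put $w_e=\bL_i^2h_e$. Moving $\bL_j$ onto $h_e$,
replacing it by $-\bL_i$ and using the commutator gives
\begin{equation}\label{bond}
(\bL_i\times\bL_j)h_e=\bI_e,\qquad
(\bL_i\times\bL_j)^aI_e^b=(L_i^aL_i^b+L_i^bL_i^a-\delta_{ab}\bL_i^2)h_e .
\end{equation}
The second expression is symmetric in $a,b$ and has trace $-w_e$.

For a function $\phi$ on sites write $d\phi_e=\phi_i-\phi_j$ and
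$\bL(\phi)=\sum_i\phi_i\bL_i$. For a function $a$ on bonds write
$\bI(a)=\sum_ea_e\bI_e$. Then
\begin{equation}\label{first}
\bL(\phi)\cH=\bI(d\phi),\qquad
L^a(\phi)I^a(d\phi)=\sum_e(d\phi_e)^2(L_i^a)^2h_e\quad\text{(no sum on $a$).}
\end{equation}
For an antisymmetric function $\omega(i,j)$ of two arbitrary sites put
\[
\bD_\omega=\tfrac12\sum_{i,j}\omega(i,j)\,\bL_i\times\bL_j,\qquad
\bQ_\omega=\tfrac12\sum_{i,j}\omega(i,j)\,(\bL_i\cH)\times(\bL_j\cH).
\]
By (\ref{bond}),
\begin{equation}\label{M}
\bM_\omega:=e^{\cH}\bD_\omega e^{-\cH}=\bQ_\omega-\bI(\omega),
\end{equation}
where $\bI(\omega)$ involves only the values $\omega_e$ on bonds.

\emph{The measure.} Write the spins in $B_r$ as $g\sigma$ with $g\in{\rm SO}(3)$,
and fix $\sigma$ as well as $\tau$. In this proof $\av\cdot$ and $\|\cdot\|_2$
refer to the resulting Gibbs measure for $g$ and the spins in the annulus
$B_{4r}\setminus B_r$, with Haar reference measure for $g$. Let $p(g)$ be the
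marginal density of $g$. Since $\int F(g\sigma)dg=0$, it suffices to bound
$\int|p-1|\,dg$ uniformly in $\sigma$ and $\tau$. By the Poincar\'e inequality on
SO(3), it is enough to bound $\int|\nabla p|\,dg$.

Take $o$ as origin and let $\phi_i=\Phi(i/r)$, where $\Phi(s)$ is smooth, equal to
1 for $|s|\le2$ and to 0 for $|s|\ge3$. The operator $\bL(\phi)$ rotates $B_r$
rigidly and can be integrated by parts. Hence
\begin{equation}\label{score}
\nabla p(g)=-p(g)\av{\bI(d\phi)\,|\,g},\qquad
\|\bI(d\phi)\|_2^2=\sum_e(d\phi_e)^2\av{w_e}\le C .
\end{equation}
If $\omega$ is supported on pairs of sites in the annulus, integration by parts
gives $\av{\bM_\omega|g}=0$ and $\av{\bM_\omega G}=\av{\bD_\omega G}$ for smooth
$G$. In particular, by (\ref{bond}),
\begin{equation}\label{MI}
\av{\bM_\omega\cdot\bI(a)}=-\sum_e\omega_ea_e\av{w_e}.
\end{equation}

Let $\kappa(s)$ be smooth and even, equal to 1 for $|s|\le1$ and to 0 for
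$|s|\ge2$. For $1\le k\le n=\lfloor\log_4(r/5)\rfloor$ define
\[
\omega_k(i,j)=(\phi_i-\phi_j)\,\kappa\bigl((i-j)/4^k\bigr),
\]
and write $\bD_k,\bQ_k,\bM_k$ accordingly. Each $\omega_k$ is supported in the
annulus and equals $d\phi$ on bonds. Thus $\av{\bQ_k|g}=\av{\bI(d\phi)|g}$ for
every $k$. We claim that
\begin{equation}\label{claim}
\av{\bQ_l\cdot\bQ_k}=0\quad(l<k),\qquad \|\bQ_k\|_2\le C .
\end{equation}
Given this, $\int|\nabla p|\,dg\le\|n^{-1}\sum_k\bQ_k\|_2\le Cn^{-1/2}$, which
proves the lemma.

\emph{Orthogonality.} Equations (\ref{M})--(\ref{MI}) give
$\av{\bQ_k\cdot\bI(d\phi)}=0$. Therefore
\[
\av{\bQ_l\cdot\bQ_k}=\av{\bM_l\cdot\bQ_k}=\sum_a\av{D_l^aQ_k^a}.
\]
In terms of bonds $e=(i,j)$ and $e'=(i',j')$,
\[
\bQ_k=\tfrac12\sum_{e,e'}
\bigl[\omega_k(i,i')-\omega_k(j,i')-\omega_k(i,j')+\omega_k(j,j')\bigr]\,
\bI_e\times\bI_{e'} .
\]
Suppose an end of $e$ lies within $2\cdot4^l$ of an end of $e'$. Then all four
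distances in the bracket are at most $2\cdot4^l+2\le4^k$, so $\kappa=1$ in each
term and the bracket vanishes. For the remaining pairs, no term of $\bD_l$
differentiates both currents, and
\[
\sum_aD_l^a(\bI_e\times\bI_{e'})^a
=\sum_{a,b,c}\epsilon_{abc}
\bigl[(D_l^aI_e^b)I_{e'}^c+I_e^b(D_l^aI_{e'}^c)\bigr]=0
\]
by the symmetry in (\ref{bond}).

\emph{Norm.} Let $\chi$ be real and supported in the annulus, and put
$Y=I^a(d\chi)$. Then $\av{Y^2}=\av{L^a(\chi)Y}$ and
$\av{Y^4}=3\av{Y^2L^a(\chi)Y}$. So (\ref{first}) gives
\begin{equation}\label{fourth}
\av{Y^4}\le C\Bigl(\sum_e(d\chi_e)^2\Bigr)^2 .
\end{equation}
Put $\ell=4^k$. Choose a smooth $\theta$ supported in the unit disc with
$\sum_{u\in\mathbb Z^2}\theta(s-u)=1$. Split $\omega_k$ into the pieces
\[
\omega^u(i,j)=\omega_k(i,j)\,\theta\Bigl(\frac{i+j}{2\ell}-u\Bigr).
\]
At most $C(r/\ell)^2$ of them are nonzero. Each of these involves only sites
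within $2\ell$ of $\ell u$, and the disc of radius $3\ell$ about $\ell u$ lies in
the annulus.

In the variables $s=i/\ell-u$ and $s'=j/\ell-u$, each derivative of
$(r/\ell)\omega^u$ is bounded uniformly in $r,\ell,u$. Expand this function in a
Fourier series on $[-\pi,\pi]^4$. Multiply by $\chi(s)\chi(s')$, where $\chi$ is a
smooth cutoff equal to 1 for $|s|\le2$ and to 0 for $|s|\ge3$. This gives
\[
\bQ_{\omega^u}=\frac{\ell}{2r}\sum_{\nu,\nu'\in\mathbb Z^2}c_{\nu\nu'}\,
\bI(d\chi_\nu)\times\bI(d\chi_{\nu'}),\qquad
\chi_\nu=\chi(s)e^{{\rm i}\nu\cdot s},
\]
with coefficients that decay uniformly faster than any power. Since
$\sum_e|d\chi_\nu|^2\le C(1+|\nu|)^2$, (\ref{fourth}) yields
$\|\bQ_{\omega^u}\|_2\le C\ell/r$.

Next, $|\omega^u_e|\le C/r$, and $\omega^u_e\ne0$ on at most $C\ell^2$ bonds. By
(\ref{M}) and (\ref{MI}),
\[
\|\bM_{\omega^u}\|_2^2
=\av{\bM_{\omega^u}\cdot\bQ_{\omega^u}}+\sum_e(\omega^u_e)^2\av{w_e}
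\le C\frac\ell r\|\bM_{\omega^u}\|_2+C\frac{\ell^2}{r^2},
\]
so $\|\bM_{\omega^u}\|_2\le C\ell/r$. If $|u-u'|>5$, then $\bD_{\omega^u}$
annihilates $\bM_{\omega^{u'}}$, and the two pieces are orthogonal. Summing over
$u$ gives $\|\bM_k\|_2\le C$. Together with (\ref{score}) this proves
(\ref{claim}).
\end{proof}

The function $\tau\mapsto\av F_{4r,\tau}$ is again centred and depends only on
spins in $B_{5r}$. The lemma can therefore be applied successively at the radii
$r,5r,25r,\dots$, with contraction factors that tend to zero. The decay is thus
faster than any power, as was found for the projective models in Ref.~\cite{Osh}.
We need only that, for a bond $e$ at $o$ and uniformly in the couplings,
\begin{equation}\label{power}
\sup_\tau|\av{\bI_e}_{r,\tau}|\le Cr^{-3}.
\end{equation}

\subsection{Corrected rotations}

We now work on a large torus with graph distance $d(i,j)$. No constant depends on
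its size. For a Hamiltonian $\cH$ and a vector field
$U=\sum_i\mathbf u_i\cdot\bL_i$ on configuration space, put
\[
\partial U=U\cH-{\rm div}\,U,\qquad {\rm div}\,U=\sum_i\bL_i\cdot\mathbf u_i .
\]
Then
\begin{equation}\label{parts}
\av{G\,\partial U}=\av{UG},\qquad \partial(fU)=f\,\partial U-Uf .
\end{equation}
An observable of the form $\partial U$, with $U$ localized, is therefore almost
uncorrelated with distant spins. To produce such representations we correct the
rotation of a region by terms on its boundary. This idea is borrowed from the
dressed charge operators of gapped quantum systems~\cite{BBDF}.

We need some bookkeeping. A \emph{type} $X$ is a connected set of sites with
multiplicities $X(i)\ge1$, and $|X|=\sum_iX(i)$. A \emph{function term} $f$ of
type $X$ is a polynomial in the spins of $X$, of degree at most $X(i)$ in $\bS_i$.
Its size is $|f|=\|f\|_\infty$. Rotations and the operators $L_i^a$ preserve the
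type. Bernstein's inequality for trigonometric polynomials gives
\begin{equation}\label{bern}
|L_i^af|\le X(i)\,|f| .
\end{equation}
A \emph{field term} of type $X$ is a field $U=\sum_{i\in X}\mathbf u_i\cdot\bL_i$
whose coefficients have type $X$. Its size is $|U|=\sum_{i,a}|u_i^a|$. A triple of
terms of one type is \emph{covariant} if it transforms as a vector under global
rotations, and its size is the sum of the three sizes. Multiplicities add in
products.

A \emph{series} is a countable list of terms, and also stands for their sum. Its
norms are
\[
\|F\|_{\mu,p}=\sum_{\rm terms}|X|^pe^{\mu|X|}|f|,\qquad
\|F\|_\mu=\|F\|_{\mu,0}.
\]
A \emph{family} assigns to each site, or to each bond, a series whose types all
contain that site or bond. Its norm is the supremum of the norms of these series.
A type containing $i$ and $j$ has $|X|\ge1+d(i,j)$, and
$\sum_j(1+d(i,j))^{-3}\le C$. Hence, summing over all terms of a family whose type
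contains a given site $i$,
\begin{equation}\label{count}
\sum_{X\ni i}|X|^pe^{\mu|X|}|f|\le C\|F\|_{\mu,p+3}.
\end{equation}

Let $\cH$ be rotation invariant. A \emph{corrector} for $\cH$ is a pair of bond
families $\bU_e$ and $\bR_e$, made of covariant triples of field terms and of
function terms respectively, such that for every set of sites $\Gamma$
\begin{equation}\label{corr}
\partial\bigl(\bL(1_\Gamma)-\bU_\Gamma\bigr)=\bR_\Gamma,\qquad
\bU_\Gamma=\sum_e(d1_\Gamma)_e\bU_e,\quad
\bR_\Gamma=\sum_e(d1_\Gamma)_e\bR_e .
\end{equation}
Only bonds that leave $\Gamma$ contribute to these sums. For $\cH_{\rm iso}$,
(\ref{corr}) holds whenever $\bI_e=\partial\bU_e+\bR_e$ for all $e$.

A corrector provides an approximate inverse of $\partial$. Let $f$ be a centred
term of type $X$, let $\bL=\sum_i\bL_i$, and put $\bq=-\bL(\bL^2)^{-1}f$. Then
$\bq$ has type $X$ and $\bL\cdot\bq=-f$. Also $|\bq|\le C|f|$ with an absolute
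constant, because $\bq$ is the convolution of $f$ over SO(3) with the gradient of
the Green function of the Laplacian, which is integrable. Given an integer
$s\ge1$, let $\Gamma$ be the set of sites within graph distance $s$ of $X$, and
define
\begin{equation}\label{WE}
W[f]=\bq\cdot\bigl(\bL(1_\Gamma)-\bU_\Gamma\bigr),\qquad
E[f]=-\bq\cdot\bR_\Gamma-\sum_aU_\Gamma^a(q^a).
\end{equation}
By (\ref{parts}) and (\ref{corr}),
\begin{equation}\label{hom}
f=\partial W[f]+E[f].
\end{equation}

We expand (\ref{WE}) into terms, keeping each sum over $a$ within one term. Three
properties will be used.
\begin{enumerate}
\item[(i)] The product of $\bq$ with a term of $\bU_e$ or $\bR_e$ of type $Y$ is
given the type $X+Y$ plus a path of at most $s$ sites joining $X$ to $e$. The term
$\bq\cdot\bL_i$ is given the type $X$ plus such a path to $i$.
\item[(ii)] A term of $\bU_\Gamma$ of type $Y$ annihilates $\bq$ unless $Y$ meets
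$X$. In that case $Y$ has diameter greater than $s$. The result has type $X+Y$ and
size at most $C|X||U||f|$.
\item[(iii)] Each term depends linearly on $f$, and this dependence commutes with
global rotations. Thus the terms of $E[f]$ are centred, covariant triples give
covariant triples, and invariance under any given rotation is preserved.
\end{enumerate}

\begin{lemma}\label{lem2}
There are a constant $b$ and arbitrarily large integers $n$, depending only on
$\beta$, such that on all sufficiently large tori $\cH_{\rm iso}$ has a corrector
with
\[
\|\bU\|_{2/n,16}\le b,\qquad\|\bR\|_{2/n}\le e^{-n}.
\]
\end{lemma}

\begin{proof}
Centre $B_r$ at an end of $e$, and let $\cH_B$ be the sum of $h_{e'}$ over the
bonds that touch $B_r$. Consider the Poisson equation
\[
\sum_{i\in B_r}\bL_i^2\psi=-e^{-\cH_B}\bigl(I_e^a-\av{I_e^a}_{r,\tau}\bigr)
\]
on a product of spheres. Its right side integrates to zero, so it has a solution
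that is smooth jointly in the spins and in $\tau$. The field with
$\mathbf u_i=e^{\cH_B}\bL_i\psi$ for $i\in B_r$ satisfies
$\partial U=I_e^a-\av{I_e^a}_{r,\tau}$.

Approximate its coefficients by polynomials in the $C^1$ norm. Then average over
rotations to make the triple covariant. This commutes with $\partial$ and leaves
$\bI_e$ unchanged. By (\ref{power}) we obtain $\bI_e=\partial\bU_e+\bR_e$ with
$|\bR_e|<Cr^{-3}$, and with types of diameter at most an integer $s_0\le Cr$. The
strict inequality persists for nearby couplings, and the finitely many relevant
couplings range over a compact set. So, for fixed $r$, the sizes $|\bU_e|$ are
bounded and $|X|\le\ell_0$, uniformly in the couplings. We may take
$\ell_0\ge s_0$.

Now iterate $(\bU,\bR)\mapsto(\bU+W[\bR],E[\bR])$, acting on each component of
each term, with $s=s_k=3^ks_0$ at step $k=0,1,\dots$. By (\ref{hom}) each pair is
a corrector. By (i) and induction, after $k$ steps all types have diameter at most
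$s_k$ and $|X|\le3^k\ell_0$, so the terms in (ii) never occur. Each $\Gamma$ has
at most $Cs_k^2$ sites. Hence, with $\varepsilon_k=\|\bR^{(k)}\|_0$ and an
absolute constant $C_1\ge1$,
\[
\varepsilon_{k+1}\le C_1s_k^2\varepsilon_k^2,\qquad
\|W[\bR^{(k)}]\|_0\le C_1s_k^2\varepsilon_k\bigl(1+\|\bU^{(k)}\|_0\bigr).
\]
The numbers $x_k=9C_1s_k^2\varepsilon_k$ satisfy $x_{k+1}\le x_k^2$. Fix $r$ so
large that $x_0\le1/e$. Then $\varepsilon_k\le e^{-2^k}$, the norms
$\|\bU^{(k)}\|_0$ are bounded, and $\|W[\bR^{(k)}]\|_0\le Ce^{-2^k}$.

For $n=2^{k-1}$ it follows that
\[
\|\bU^{(k)}\|_{2/n,16}\le C\sum_{l\ge0}(3^l\ell_0)^{16}
e^{4\ell_0(3/2)^l-2^{l-1}}=:b<\infty .
\]
Also $\|\bR^{(k)}\|_{2/n}\le e^{4\ell_0(3/2)^k-2^k}\le e^{-n}$ for all large $k$.
\end{proof}

In this iteration the range grows faster than the logarithm of the accuracy, so it
gives only stretched exponential decay. To keep a fixed exponential rate we
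continue with much thinner regions $\Gamma$. For a series or family $F$ of centred
terms, take $s=\lceil\sqrt n\,\rceil$ and put
\[
W_nF=\sum_{|X|\le n^3}W[f],\qquad
E_nF=\sum_{|X|\le n^3}E[f]+\sum_{|X|>n^3}f .
\]
Again $F=\partial W_nF+E_nF$.

\begin{lemma}\label{lem3}
Let $0\le m\le1/2$, $n\ge2$ and $m_n=m+1/n$. Suppose the corrector satisfies
$\|\bU\|_{m_n,16}\le b+1$ and $\|\bR\|_{m_n}\le e^{-n}$. Then, with $C$ depending
only on $b$,
\begin{gather*}
\|W_nF\|_{m_n,16}\le Cn^{52}e^{\sqrt n}\|F\|_{m_n},\\
\|E_nF\|_{m_n}\le C\|F\|_{m_n},\qquad
\|E_nF\|_{m_{n+1}}\le Cn^{-1}\|F\|_{m_n}.
\end{gather*}
\end{lemma}

\begin{proof}
For $|X|\le n^3$ the set $\Gamma$ has at most $C|X|s^2\le Cn^4$ sites and boundary
bonds. The path in (i) costs a factor of at most $e^s$, and
$(|X|+s+|Y|)^{16}\le Cn^{48}|Y|^{16}$. This gives the first bound. By (i) and
(ii), the terms with $|X|\le n^3$ contribute to $\|E_nF\|_{m_n}$ at most
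\[
Cn^4\bigl(e^{s}e^{-n}+n^3s^{-16}(b+1)\bigr)\|F\|_{m_n}\le Cn^{-1}\|F\|_{m_n}.
\]
The other terms are unchanged. Their weight decreases by a factor of at least
$e^{n^3/(n(n+1))}\ge e^{n/2}$ when $m_n$ is replaced by $m_{n+1}$.
\end{proof}

\subsection{Removing the anisotropy}

A centred perturbation has approximately the form $\partial W$, so to first order
it can be removed by moving the spins along $W$. We iterate this observation. The
scheme combines Moser's flow method~\cite{Mos} with a KAM type iteration, of the
kind used by Bravyi, Hastings and Michalakis~\cite{BHM} for quantum Hamiltonians.

Choose a large $n_0$ from Lemma~\ref{lem2} and put $m=1/n_0$, so that
$m_{n_0}=2/n_0$. For $n\ge n_0$ we construct a rotation invariant Hamiltonian
$\cH_n$, a corrector $(\bU^n,\bR^n)$ for it, and a site family $P_n$ such that
\begin{equation}\label{ind}
\|\bU^n\|_{m_n,16}\le b+1,\qquad \|\bR^n\|_{m_n}\le e^{-n},\qquad
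\|P_n\|_{m_n}\le e^{-2n}.
\end{equation}
A site family also stands for its sum over sites. We start from
$\cH_{n_0}=\cH_{\rm iso}$, the corrector of Lemma~\ref{lem2}, and
$P_{n_0}=(A-1)\sum_eK_eS_i^zS_j^z$, with each bond assigned to its first site. The
last condition in (\ref{ind}) then holds if
\[
|A-1|\le\delta:=e^{-2n_0-2}/(6\beta).
\]
The constants in the inductive step do not depend on $n_0$. Each inequality below
is asserted for $n_0$ sufficiently large.

\emph{The change of variables.} Write $P_n=\bar P+P^\circ$, where $\bar P$
consists of the rotation averages of the terms of $P_n$. The terms of $P^\circ$
are centred. Put
\[
\cH_{n+1}=\cH_n+\bar P,\qquad W=W_nP^\circ .
\]
Lemma~\ref{lem3} gives $\|W\|_{m_n,3}\le e^{-n}$. By (\ref{bern}) and
(\ref{count}), any series $F$ satisfies
$\|WF\|_\mu\le C\|W\|_{\mu,3}\|F\|_{\mu,1}$. Divide $m_n-m_{n+1}$ into $k$ equal
parts, and use $xe^{-\gamma x}\le1/(e\gamma)$ and $(k/e)^k\le k!$. This gives
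\[
\|W^kF\|_{m_{n+1}}\le k!\,(Cn^2e^{-n})^k\|F\|_{m_n}.
\]
By Taylor's theorem, composition with the time $t$ flow of $-W$ is therefore given
by the series $e^{-tW}$ for $0\le t\le1$, and
\begin{equation}\label{lie}
\|(e^{-tW}-1)F\|_{m_{n+1}}\le Cn^2e^{-n}\|F\|_{m_n}.
\end{equation}

Let $\Psi_n$ be the time one flow. The logarithm of its Jacobian is
$-\int_0^1e^{-tW}{\rm div}\,W\,dt$. Changing variables by $\Psi_n$ thus turns
$\cH_n+P_n$ into
\[
\cH_n+e^{-W}P_n-\int_0^1e^{-tW}\partial W\,dt ,
\]
where $\partial$ refers to $\cH_n$. Since $\partial W=P^\circ-E_nP^\circ$, this
equals $\cH_{n+1}+P_{n+1}$ with
\[
P_{n+1}=E_nP^\circ+(e^{-W}-1)P_n
-\int_0^1(e^{-tW}-1)(P^\circ-E_nP^\circ)\,dt .
\]
By Lemma~\ref{lem3} and (\ref{lie}),
$\|P_{n+1}\|_{m_{n+1}}\le C(n^{-1}+n^2e^{-n})e^{-2n}\le e^{-2n-2}$.

\emph{The new corrector.} We first define the current of $\bar P$. For each of its
terms $f$, choose a spanning tree of its type. To a bond $e=(i,j)$ of the tree
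assign $\bL(1_{X_e})f$, where $X_e$ is the component containing $i$ when $e$ is
deleted. For any $\phi$, the function $\phi-\sum_ed\phi_e1_{X_e}$ is constant on
the tree, and $\bL f=0$. Collecting these contributions gives a covariant bond
family $\bar\bI_e$ with $\bL(\phi)\bar P=\sum_ed\phi_e\bar\bI_e$.

Passing from $\cH_n$ to $\cH_{n+1}$ adds $U\bar P$ to $\partial U$. Hence
\[
\bU_e^{n+1}=\bU_e^n+W_n\bR_e^n,\qquad
\bR_e^{n+1}=E_n\bR_e^n+\bar\bI_e-\bU_e^{n+1}\bar P
\]
satisfy (\ref{corr}) for $\cH_{n+1}$. The total increase in the norm of $\bU$ is
at most $\sum_{n\ge n_0}Cn^{52}e^{\sqrt n-n}\le1$. By (\ref{bern}) and
(\ref{count}), the last two parts of $\bR^{n+1}$ have $m_{n+1}$-norm at most
$C\|\bar P\|_{m_{n+1},4}\le Cn^8e^{-2n}$. Thus
\[
\|\bR^{n+1}\|_{m_{n+1}}\le Cn^{-1}e^{-n}+Cn^8e^{-2n}\le e^{-n-1},
\]
and the induction is complete.

\emph{The limit.} From now on $n_0$ is fixed. Let $F$ be a function term. By
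(\ref{lie}), $F\circ\Psi_{n_0}\circ\dots\circ\Psi_n$ converges to a series
$\widetilde F$ with $\|\widetilde F\|_m\le C\|F\|_{2m}$. All its types contain the
type of $F$. Applying this to the spin components shows that, on the given torus,
the compositions converge in $C^1$ to a map $\Psi$, and
$\widetilde F=F\circ\Psi$.

Likewise $\cH_n$ converges in $C^1$ to a rotation invariant $\cH_\infty$, while
$P_n\to0$ uniformly. Therefore, for continuous $G$,
\begin{equation}\label{conj}
\av G=\av{G\circ\Psi}_\infty ,
\end{equation}
where the left side refers to (\ref{general}) and the right side to $\cH_\infty$.
The correctors converge to a corrector for $\cH_\infty$ with $\bR=0$ and
$\|\bU\|_{m,16}\le b+1$.

Finally, each term of $P_{n_0}$ is invariant under the three rotations by $\pi$
about the coordinate axes. By (iii) and induction, so is each term of every $P_n$
and of every $W$. Hence $\Psi$ commutes with these rotations.

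\subsection{Exponential decay}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Take $r$ so large that $F$ depends only on spins in $B_r$. Embed $B_r$ and its
neighbours in a much larger torus, and give $F$ a type containing $o$. The
function $\widetilde F$ is odd, so its rotation average vanishes. We may therefore
subtract from each of its terms the average of that term. This at most doubles the
norm and makes every term centred.

Apply Lemma~\ref{lem3} to $\cH_\infty$, with $m/2$ in place of $m$ and with
$n\ge2n_0$, so that $m/2+1/n\le m$. Put $F_{2n_0}=\widetilde F$ and
$F_{n+1}=E_nF_n$. The norms $\|F_n\|_{m/2+1/n}$ decrease by a factor of at least
$e$ at each step. Hence $W_*=\sum_nW_nF_n$ satisfies
\[
\widetilde F=\partial W_*,\qquad \|W_*\|_{m/2,16}\le C_F .
\]
A term of $W_*$, of type $X\ni o$, acts on a term of $\widetilde{\bS}_i$, of type
$Y\ni i$, only if $X$ meets $Y$. This forces $|X|+|Y|\ge d(o,i)$, and so
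$\|W_*\widetilde{\bS}_i\|_\infty\le C_Fe^{-md(o,i)/2}$. Equations (\ref{conj}) and
(\ref{parts}) and the chain rule now give, for smooth $G$,
\begin{equation}\label{key}
|\av{FG}|=|\av{W_*(G\circ\Psi)}_\infty|
\le C_F\sum_ie^{-md(o,i)/2}\av{|\bL_iG|}.
\end{equation}

It remains to obtain a bound for each boundary condition. The function
$f(\tau)=\av F_{r,\tau}$ depends on the $k\le Cr$ spins adjacent to $B_r$. It
satisfies $|\bL_if|\le C_F$, since this derivative is a covariance of two bounded
functions. Taking $G=f^{2l-1}$ in (\ref{key}) gives
\[
\av{f^{2l}}\le2l\eta\av{f^{2l-2}},\qquad \eta=C_F\,re^{-mr/2}.
\]
Hence $\av{f^{2k}}\le(2k\eta)^k$.

Let $M=\max|f|$. We have $|f|\ge M/2$ whenever each of the $k$ spins is within
$M/(C_Fr)$ of its value at a maximum. The conditional density of one spin given
all the others is bounded below. So this event has probability at least
$(M/C_Fr)^{2k}$, after $C_F$ is enlarged. Therefore
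$M^2/(2C_Fr)\le(2k\eta)^{1/2}$, and so $M\le C_F\,re^{-mr/8}$. This proves
(\ref{decay}) with $\xi=9/m$.
\end{proof}

\subsection{Stiffness and vorticity}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The anisotropic term is unaffected by rotations of individual spins about $z$, and
$I_e^z$ is odd. On the torus $\av{I_e^z}=0$, and
\[
\cF''(0)=T\sum_{e,e'}a_e\Pi_{ee'}a_{e'},\qquad
\Pi_{ee'}=\delta_{ee'}\av{(L_i^z)^2h_e}-\av{I_e^zI_{e'}^z}.
\]
Theorem~\ref{thm1} gives $|\Pi_{ee'}|\le Ce^{-c\,d(e,e')}$. Integrating
$L^z(\phi)$ by parts gives $\sum_{e'}\Pi_{ee'}d\phi_{e'}=0$ for every $\phi$.

Suppose $a$ is a gradient on a disc of radius $r_e\ge0$ around $e$. Write
$a=d\phi$ there, with $|\phi|\le Cr_e$, and set $\phi=0$ outside. Replacing
$a_{e'}$ by $a_{e'}-d\phi_{e'}$ removes all bonds $e'$ in the disc from the sum.
Hence, with a smaller $c$,
\begin{equation}\label{resp}
|\cF''(0)|\le CT\sum_e|a_e|\,e^{-cr_e}.
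\end{equation}
For the uniform twist we may take $r_e=N/4$, which bounds $\rho_N$. For the
vortex, $r_e$ is, up to an additive constant, the distance from $e$ to the core or
to the edge of the rhombus, whichever is smaller. The bonds nearer the core
contribute $O(1)$ to the sum in (\ref{resp}). Of the others, $O(N)$ lie at each
distance from the edge, and they have $a_e=O(1/N)$. They too contribute $O(1)$, so
$|V_N|\le CT$.

For the last statement, apply the vortex twist to $B_r$ with boundary condition
$\tau$. At $t=1$, rotating every spin by its polar angle removes the twist and
replaces $\tau$ by $\tau'$. For $0\le t\le1$, $\cF'(t)/T$ is the sum over $e$ of
$a_e$ times the mean twisted current on $e$. In a disc around $e$ that avoids the
core and the boundary, $a=d\phi$, and rotating $\bS_i$ by $t\phi_i$ removes the
twist. Theorem~\ref{thm1} holds for all boundary conditions on this disc, so the
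mean current is at most $Ce^{-cr_e}$. The same summation gives $|\cF'(t)|\le CT$,
and we integrate over $t$.
\end{proof}

\subsection{The phase diagram}

For model (\ref{model}), let $T_*(A)$ be the infimum of those $T_0$ such that a
bound of the form (\ref{decay}) holds at every $T\ge T_0$. Above $T_*(A)$ no spin
component has power law correlations or long range order, and the vector chirality
is disordered. The proof of Theorem~\ref{thm2} shows that the stiffness and the
vorticity modulus also vanish there. Thus $T_*(A)$ bounds both easy-axis KT lines,
the easy-plane KT line and the chiral line. Theorem~\ref{thm1} with $\beta=J/T_0$
shows that $T_*(A)\le T_0$ for $|A-1|\le\delta(J/T_0)$. Since $T_0>0$ is
arbitrary,
\begin{equation}
T_*(1)=0,\qquad\lim_{A\to1}T_*(A)=0 .
\end{equation}
All four lines therefore end at zero temperature, and they do not form the finite
temperature multicritical point suggested in Ref.~\cite{SS}. The different
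behaviour of stiffness and vorticity reported at $A=1$ cannot persist on large
scales, since both moduli vanish at every $T>0$.

Two questions remain open. First, the proof gives no useful values of $\delta$ and
$\xi$. It does not say how fast the lines fall, and it is compatible with a sharp
crossover near $T=0.3J$ on the lattices accessible to simulation. Second, it gives
no control over correlations of rotation invariant observables such as the energy
or the vortex density. A weak singularity in those quantities, as envisaged in
Ref.~\cite{KYO}, is not excluded. If one exists, it is not the endpoint of the KT
or chiral lines, and an imposed vortex has bounded free energy on both sides of
it.

\begin{thebibliography}{99}
\bibitem{KM} H. Kawamura and S. Miyashita, J. Phys. Soc. Jpn. {\bf 53}, 4138
(1984).
\bibitem{KT} J. M. Kosterlitz and D. J. Thouless, J. Phys. C {\bf 6}, 1181 (1973).
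\bibitem{SX} B. W. Southern and H.-J. Xu, Phys. Rev. B {\bf 52}, R3836 (1995).
\bibitem{KK} H. Kawamura and M. Kikuchi, Phys. Rev. B {\bf 47}, 1134 (1993).
\bibitem{SS} W. Stephan and B. W. Southern, \emph{Is there a phase transition in
the isotropic Heisenberg antiferromagnet on the triangular lattice?},
arXiv:cond-mat/0009115.
\bibitem{SS2} W. Stephan and B. W. Southern, arXiv:cond-mat/9911403.
\bibitem{Cap} L. Capriotti, R. Vaia, A. Cuccoli and V. Tognetti,
arXiv:cond-mat/9711104.
\bibitem{KYO} H. Kawamura, A. Yamamoto and T. Okubo, J. Phys. Soc. Jpn. {\bf 79},
023701 (2010).
\bibitem{WEA} M. Wintel, H. U. Everts and W. Apel, arXiv:cond-mat/9508128.
\bibitem{MM} T. Misawa and Y. Motome, arXiv:1004.4927.
\bibitem{OAI} OpenAI, \emph{Exponential decay in two-dimensional classical O(n)
models}, preprint (2026), github.com/openai/math.
\bibitem{DHY} J. Ding, F. Huang and P. Yang, \emph{Exponential decay for the
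two-dimensional Heisenberg model}, arXiv:2611.04908.
\bibitem{Li} R. Li, \emph{A short proof of exponential decay in two-dimensional
O(N) models}, arXiv:2612.44513.
\bibitem{Pei} Y. R. Pei, \emph{The massive phase of the two-dimensional Heisenberg
model is stable under small anisotropy}, arXiv:2611.01532.
\bibitem{Osh} M. Oshikawa, \emph{Faster-than-power-law decay of order parameter
correlations in the two-dimensional RP$^2$ model: a rigorous result by
vibe-proving}, arXiv:2610.41256.
\bibitem{Mer} N. D. Mermin, J. Math. Phys. {\bf 8}, 1061 (1967).
\bibitem{BBDF} S. Bachmann, A. Bols, W. De Roeck and M. Fraas, Commun. Math. Phys.
{\bf 375}, 1249 (2020).
\bibitem{Mos} J. Moser, Trans. Amer. Math. Soc. {\bf 120}, 286 (1965).
\bibitem{BHM} S. Bravyi, M. B. Hastings and S. Michalakis, J. Math. Phys.
{\bf 51}, 093512 (2010).
\end{thebibliography}
\end{document}
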